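\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\newenvironment{ilist}
 {\begin{enumerate}[label=\textup{(\roman*)},itemsep=3pt,leftmargin=25pt]}
 {\end{enumerate}}

\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fm{\mathfrak{m}}
\def\bs{\backslash}
\def\GsD{\Gamma\bs D}
\def\dist{\mathrm{dist}}
\def\ddc{dd^c}

\begin{document}
\title{Effective embeddings of period images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Baily and Borel, automorphic forms of one fixed weight embed every subvariety of an arithmetic quotient of a hermitian symmetric domain. For arbitrary period maps the Griffiths line bundle is now known to be ample on the image, but the proofs do not say which power gives an embedding. We answer this question for compact period images, with arbitrary singularities: a power that is \emph{linear} in the Hodge volume is very ample. The constant depends only on the period domain and the injectivity radius. For integral variations whose monodromy group has no unipotent elements it depends only on the Hodge numbers, and we obtain polynomial bounds for the projective degree, genus and Betti numbers of all such period images. The proof rests on an extension theorem that needs neither pseudoconvexity nor positivity away from the subvariety. It gives a numerical criterion for very ampleness, of optimal order, for projective subvarieties of any complex manifold.
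\end{abstract}
\maketitle

\section{Introduction}

Let $D$ be a period domain, or a Mumford--Tate domain, of effective $Q$--polarized Hodge structures on a vector space $V$. Let $G\subset\mathrm{Aut}(V_\bR,Q)$ be the real Lie group that acts transitively on $D$, and let $\Gamma\subset G$ be discrete. Consider a period map $\Phi:B\to\GsD$ on a smooth, connected, quasi-projective variety, and write $\wp$ for the closure of its image. The Hodge bundles $\cF^p$ define the \emph{Griffiths bundle}
\begin{equation}\label{E:Lambda}
  \Lambda \ = \ \bigotimes_{p\ge1}\det(\cF^p)\,.
\end{equation}
Sections of $\Lambda^m$ over $\wp$ play the role of automorphic forms of weight $m$.

In the classical case, where $D$ is hermitian and $\Gamma$ is arithmetic, $\Lambda$ is ample on the Satake--Baily--Borel compactification of $\GsD$ \cite{BB}. So one weight embeds every $\wp$. In the non-classical case $\GsD$ is in general not algebraic \cite{GRT}, and the sections must be produced on $\wp$ itself. Griffiths conjectured that there are enough of them \cite[\S10]{Gr-summary}, and treated the case of compact $\wp$ \cite[Theorem 9.7]{Gr3}. An approach to the Satake--Baily--Borel completion of $\wp$ by extension of holomorphic functions was developed by Green, Griffiths and Robles \cite{GGR,Rob}. The qualitative problem was solved with o-minimal methods.

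\begin{theorem}[\cite{BBT,BFMT}]\label{T:known}
Suppose that the variation of Hodge structure is integral and that $\Gamma$ is arithmetic. Then $\wp$ is quasi-projective, and it has a projective completion to which a power of $\Lambda$ extends as an ample line bundle.
\end{theorem}

\noindent These results leave open \emph{which} weight embeds $\wp$. The theorems of Matsusaka and Fujita type do not help, since they require control of the singularities and of the canonical class, and neither is given for a period image. In this paper we bound the weight when $\wp$ is compact.

A compact analytic subset $Y\subset\GsD$ is \emph{horizontal} if its tangent spaces at smooth points satisfy Griffiths transversality. It may be singular, reducible and of mixed dimension. If $Y_j$ are its irreducible components, then its \emph{degree}, or Hodge volume, is
\[
  \deg Y \ = \ \sum_j\, \Lambda^{\dim Y_j}\cdot Y_j \,.
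\]
Let $Y^{(k)}$ be the subspace defined by the $k$-th power of the ideal sheaf $\cI_Y$, so that $Y^{(1)}=Y$. We measure distances in $D$ with the invariant metric of \S\ref{S:hor}.

\begin{theorem}\label{T:main}
There is a constant $c_D$, depending only on $D$, with the following property. Let $\Gamma\subset G$ be discrete and torsion-free, and let $Y\subset\GsD$ be compact and horizontal, of dimension $n$. Choose $0<\rho\le1$ so that every $\gamma\ne1$ in $\Gamma$ moves every point of $D$ over $Y$ a distance at least $\rho$. If $k\ge1$ and
\[
  m \ \ge \ c_D\,k\,\rho^{-2n-2}\,\deg Y\,,
\]
then $\Lambda^m$ is very ample on $Y^{(k)}$. The same $m$ works for the preimage of $Y$ in $\Gamma'\bs D$, for every subgroup $\Gamma'\subset\Gamma$ of finite index.
\end{theorem}

For integral variations, small displacements are caused by quasi-unipotent elements. Without them the group drops out of the estimate.

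\begin{theorem}\label{T:aniso}
Let $\Phi:B\to\GsD$ be the period map of an integral polarized variation of Hodge structure, with $\Gamma$ the monodromy group. Assume that $\Gamma$ contains no unipotent element other than $1$. Then $\wp$ is compact, and the sections of $\Lambda^m$ embed it in projective space for some
\[
  m \ \le \ c\,\deg\wp\,.
\]
If $\Gamma$ is torsion-free, then every $m\ge c\,\deg\wp$ will do. The constant $c$ depends only on the Hodge numbers.
\end{theorem}

\noindent The hypothesis holds whenever the algebraic monodromy group is $\bQ$--anisotropic. The constant is independent of $B$, the lattice, the polarization and $\Gamma$, and $\Gamma$ need not be arithmetic. It follows that these period images obey the classical bounds for subvarieties of projective space, although $\GsD$ need not be algebraic.

\begin{corollary}\label{C:bounds}
In Theorem \ref{T:aniso} let $\Gamma$ be torsion-free, and set $d=\deg\wp$, $n=\dim\wp$ and $N=\dim D$. The following hold with $c$ depending only on the Hodge numbers.
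\begin{ilist}
\item The image $\wp$ is isomorphic to a subvariety of $\bP^{2N+1}$ of degree at most $c\,d^{n+1}$. In particular, the images of bounded degree belong to finitely many algebraic families, and the Betti numbers of $\wp$ are bounded by a polynomial in $d$.
\item If $\wp$ is a curve, then its arithmetic genus is at most $c\,d^2$.
\item An irreducible compact horizontal curve $C\subset\GsD$ that is not contained in $\wp$ meets $\wp$ in at most $c\,d\,\deg C$ points.
\end{ilist}
\end{corollary}

\noindent These three statements are proved in \S\ref{S:period}. In \S\ref{S:herm} the bound is extended to non-compact period images that go to infinity only in a hermitian factor.

\subsection{Extension without pseudoconvexity}

To construct a section of $\Lambda^m$ on $Y$, one would like to prescribe it at a point and then extend. The extension theorems of Ohsawa--Takegoshi type \cite{Dem16,CDM} assume a pseudoconvex ambient manifold and a semipositive curvature condition on it. The search for plurisubharmonic (psh) exhaustions in \cite{Rob} is prompted by the first requirement. Here both fail. The curvature of $\Lambda$ on $D$ is indefinite in general, and $Y$ need not have small pseudoconvex neighborhoods.

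We extend only to an infinitesimal neighborhood of $Y$. For that it is enough to have inequalities for the degrees of line bundles on curves lying over $Y$ (Theorem \ref{T:ext}), and on those curves $\Lambda$ is positive. The remaining task is to find equations for $Y$ whose degree on these curves is controlled by the volume of $Y$ (Theorem \ref{T:ideal}). This replaces the fact that a subvariety of degree $d$ in projective space is an intersection of hypersurfaces of degree $d$.

\subsection{A numerical criterion}\label{S:crit}

Neither step uses Hodge theory. Let $X$ be a complex manifold of dimension $N$, with a hermitian metric whose $(1,1)$--form is $\omega$. A \emph{standard chart} at $p\in X$ is a biholomorphism $z_p$ from a neighborhood of $p$ onto the ball of radius $100$ in $\bC^N$, with $z_p(p)=0$ and
\[
  \tfrac12\,|v|_\omega \ \le \ |dz_p(v)| \ \le \ 2\,|v|_\omega
\]
for all tangent vectors $v$. After multiplying $\omega$ by a large constant, every point of a given compact set has one. Let $U(p,r)$ be the open metric ball of radius $r$ about $p$. The \emph{density} of a nonempty compact analytic subset $Y=\bigcup Y_j$ is
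\[
  \nu(Y) \ = \ \sup_{p\in Y}\ \sum_j\int_{Y_j\cap U(p,1)}\omega^{\dim Y_j}\,.
\]

\begin{theorem}\label{T:crit}
There is a constant $c_N$, depending only on $N$, with the following property. Let $Y\subset X$ be a compact analytic subset that is projective, and suppose that $X$ has a standard chart at every point of $Y$. Let $k\ge1$, and let $M$ be a holomorphic line bundle on a neighborhood of $Y$ such that
\begin{equation}\label{E:crit}
  M\cdot C \ \ge \ c_N\,k\,\nu(Y)\int_C\omega
\end{equation}
for every irreducible curve $C\subset Y$. Then $M$ is very ample on $Y^{(k)}$. If $n=\dim Y\ge1$, then also $H^n(Y^{(k)},M)=0$.
\end{theorem}

\noindent The proof occupies \S\S\ref{S:ideal}--\ref{S:ext}. The manifold need not be K\"ahler or compact, and no metric on $M$ is used. The linear dependence on $k\,\nu(Y)$ cannot be improved, even for Hodge line bundles on a Shimura surface (Appendix \ref{S:eg}).

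\subsection{Discussion of the results}

\subsubsection{Earlier work}
The closest result is due to Engel and Tayou \cite[\S4]{ET}. They show that in a fixed compact $\GsD$ the horizontal cycles of bounded degree form finitely many compact families. That argument is by compactness, so it gives no rate in the degree and depends on $\Gamma$. For smooth subvarieties of projective space, vanishing theorems that are linear in the degree go back to Mumford \cite{BM}. To our knowledge, Theorem \ref{T:main} is the first bound of this kind for non-classical period images.

\subsubsection{Sources of the method}
The potential in \S\ref{S:pot} is that of Lelong and Skoda \cite{Sk1}; Vigny \cite{Vig} gives a global version on compact K\"ahler manifolds. The passage to Bergman kernels and the gluing in \S\S\ref{S:berg}--\ref{S:glue} follow Demailly \cite[\S3]{Dem92}. Lifting sections across one jumping number at a time is used in \cite{Dem16}, and the vanishing on exceptional divisors belongs to the Kawamata--Shokurov method, cf.~\cite{Amb}. What we add is that these tools can be run entirely along $Y$, with constants controlled by its density.

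\subsubsection{What is not proved}
We do not obtain an effective form of Theorem \ref{T:known} for general non-compact $\wp$. The number $\rho$ tends to zero at a cusp, and we can handle this only in the situation of \S\ref{S:herm}. We also do not know whether, for the bundle $\Lambda$ itself, the weight must grow with the degree.

\section{Preliminaries and review}\label{S:prelim}

Set $\ddc=\frac{i}{\pi}\partial\overline\partial$. In \S\S\ref{S:prelim}--\ref{S:ext} the letter $c$ denotes a positive constant that depends only on $N=\dim X$, and may change from line to line. If $f_1,\dots,f_l$ are local generators of an ideal sheaf $\fc$, we write $|\fc|^2=\sum|f_i|^2$.

\subsection{Standard charts}\label{S:charts}

Suppose that $p$ has a standard chart. A path of length less than $50$ that starts at $p$ stays in the chart. It follows that
\begin{equation}\label{E:lip}
  \tfrac12\,\dist(x,y) \ \le \ |z_p(x)-z_p(y)| \ \le \ 2\,\dist(x,y)
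\end{equation}
for all $x,y\in U(p,20)$. We will use cutoff functions $0\le\chi\le1$ that equal $1$ on a ball, and are supported in a larger concentric ball inside $U(p,20)$. The radii will be absolute constants. By smoothing a Lipschitz cutoff in the chart, we may always assume $|d\chi|_\omega+|\ddc\chi|_\omega\le c$.

Let $Y=\bigcup Y_j$ be a compact analytic subset with standard charts at all of its points. Set $n_j=\dim Y_j$ and $\nu=\nu(Y)$. By \eqref{E:lip}, the set $Y\cap U(p,20)$ is covered by at most $c$ unit balls centered on $Y$. Together with Lelong's lower bound for the volume of an analytic set in a ball, this gives
\begin{equation}\label{E:mass}
  \sum_j\int_{Y_j\cap U(p,20)}\omega^{n_j} \ \le \ c\,\nu
  \qquad\text{and}\qquad \nu \ \ge \ 1/c\,.
\end{equation}

\subsection{Multiplier ideals and vanishing theorems}\label{S:mult}

For a psh function $\varphi$, let $\cJ(\varphi)$ be the sheaf of holomorphic germs $f$ such that $|f|^2e^{-2\varphi}$ is locally integrable. For ideals $\fa,\fb$ and integers $s,t\ge0$, set $\cJ(\fb^s\fa^t)=\cJ(s\log|\fb|+t\log|\fa|)$. We use five standard results.

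\begin{enumerate}[label=(\alph*),itemsep=3pt,leftmargin=25pt]
\item\label{i:nadel}
Let $\varphi$ be psh near the closure of a ball $\Omega\subset\bC^N$. Then $\cJ(\varphi)$ is coherent, and it is generated over $\Omega$ by the $f\in\cO(\Omega)$ with $\int_\Omega|f|^2e^{-2\varphi}<\infty$ \cite[Proposition 5.7 and its proof]{Dem12}.
\item\label{i:horm}
For such $\Omega$ and $\varphi$, and a $\overline\partial$--closed $(0,1)$--form $\beta$ with $\int_\Omega|\beta|^2e^{-2\varphi}<\infty$, there is a solution of $\overline\partial h=\beta$ with $\int_\Omega|h|^2e^{-2\varphi}\le C_\Omega\int_\Omega|\beta|^2e^{-2\varphi}$. The constant $C_\Omega$ is independent of $\varphi$ \cite[Theorem 4.4.2]{Hor}.
\item\label{i:skoda}
For every ideal $\fc$ and every $k\ge1$ we have $\cJ(\fc^{N+k+1})\subset\fc^k$. This is Skoda's division theorem \cite{Sk2}, applied $k$ times.
\item\label{i:local}
Let $\mu:X'\to X$ be a projective bimeromorphic morphism of complex manifolds. Let $\Delta$ be a $\bQ$--divisor with simple normal crossing support such that $-\Delta$ is $\mu$--ample. Then $R^q\mu_*\cO(K_{X'}-\lfloor\Delta\rfloor)=0$ for $q>0$ \cite[Theorem 5.1]{Fuj}.
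\item\label{i:kv}
Let $E$ be a projective manifold. Suppose that a line bundle $L$ is numerically equivalent to $K_E+\Delta+H$, where $H$ is an ample $\bQ$--divisor and $\Delta$ is a $\bQ$--divisor with simple normal crossing support and coefficients in $[0,1)$. Then $H^q(E,L)=0$ for $q>0$ \cite[Theorem 9.1.18]{Laz}.
\end{enumerate}

\subsection{Horizontal subvarieties}\label{S:hor}

The Chern form of the Hodge metric on $\Lambda$ is $G$--invariant, and is positive definite on the horizontal subbundle of $TD$ \cite[Proposition 7.15]{Gr3}. Fix a $G$--invariant hermitian metric on $D$ whose form $\omega$ agrees with this Chern form on the horizontal subbundle. The next lemma is well known. We include it because the Zariski tangent spaces of a singular horizontal subvariety need not be horizontal.

\begin{lemma}\label{L:proj}
Let $L$ be a hermitian line bundle on $(X,\omega)$ whose Chern form equals $\omega$ on a holomorphic subbundle $T'\subset TX$. Let $Y$ be a compact analytic subset that is tangent to $T'$ at its smooth points. Then
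\[
  L^{\dim Z}\cdot Z \ = \ \int_Z\omega^{\dim Z}
\]
for every irreducible subvariety $Z\subset Y$, and $Y$ is projective.
\end{lemma}

\begin{proof}
Let $Y'\to Y_j$ be a resolution of a component containing $Z$. By continuity, the differential of $Y'\to X$ takes values in $T'$ everywhere. Some subvariety of $Y'$ maps onto $Z$, so $Z$ is tangent to $T'$. This gives the formula. It also shows that the pullback of $L$ to a resolution of $Y_j$ is semipositive, and is positive off a proper analytic subset. So $Y_j$ is Moishezon \cite{Siu}, and $Y$ is an algebraic space \cite[Theorem 7.3]{Art}. The Nakai--Moishezon criterion \cite[Theorem 3.11]{Kol} now shows that $L|_Y$ is ample.
\end{proof}

\section{Equations for a subvariety}\label{S:ideal}

In this section $Y\subset X$ is a nonempty compact analytic subset with $\dim Y<N$. Let $S\supset Y$ be a compact set with a standard chart $z_p$ at every $p\in S$, and set $\nu=\nu(Y)$.

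\begin{theorem}\label{T:ideal}
There is a coherent ideal $\fa\subset\cO_X$, with zero set $Y$, that has the following property. Let $\mu:X'\to X$ be a holomorphic map from a complex manifold such that $\fa\,\cO_{X'}=\cO(-A)$ for a divisor $A$. Then
\[
  A\cdot C \ \le \ c\,\nu\int_C\mu^*\omega
\]
for every irreducible compact curve $C\subset\mu^{-1}(S)$.
\end{theorem}

\noindent The curve is allowed to lie in $A$, and that is the case we need most. Local potentials with logarithmic poles along $Y$ are constructed in \S\ref{S:pot}. They are converted to an ideal in \S\ref{S:berg}. The degree is estimated in \S\ref{S:glue}.

\subsection{Construction of local potentials}\label{S:pot}

\begin{lemma}\label{L:pot}
For each $p\in S$ there is a psh function $u_p$ on $U(p,10)$ so that:
\begin{ilist}
\item The function $u_p$ is smooth off $Y$, and $u_p-\log\dist(\cdot,Y)$ is bounded near each smooth point of $Y$.
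\item We have $u_p\le u_q+c\,\nu$ on $U(p,10)\cap U(q,10)$, for all $p,q\in S$.
\end{ilist}
\end{lemma}

\noindent The lemma is proved in \S\S\ref{S:pot1}--\ref{S:pot3}.

\subsubsection{Plurisubharmonicity}\label{S:pot1}

Let $\chi_p$ be a cutoff that equals $1$ on $U(p,13)$ and is supported in $U(p,14)$. Set $g_p(x,y)=\log|z_p(x)-z_p(y)|$. For $x\in U(p,10)\bs Y$ define
\[
  V_p(x) \ = \ \sum_j\int_{y\in Y_j}\chi_p(y)\,g_p(x,y)\,
  \big(\ddc_y\,g_p(x,y)\big)^{n_j}\,.
\]
This is a smooth function. Let $\Theta\ge0$ be the form $\ddc g_p$, computed in both variables. Each summand of $V_p$ is the direct image of $\chi_pg_p\,\Theta^{n_j}\wedge[X\times Y_j]$ under the first projection. The current of integration is closed, so $\ddc V_p$ is the sum of the fibre integrals of
\[
  \chi_p\,\Theta^{n_j+1} \ + \
  \big(g_p\,\ddc\chi_p+d\chi_p\wedge d^cg_p+dg_p\wedge d^c\chi_p\big)
  \wedge\Theta^{n_j}\,.
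\]
The first term is positive. The second is supported where $\dist(x,y)\ge3$, and there it is bounded by $c$. By \eqref{E:mass},
\[
  u_p \ = \ V_p+c\,\nu\,|z_p|^2
\]
is psh on $U(p,10)\bs Y$ for a suitable $c$. The integrand that defines $V_p$ is nonpositive where $|z_p(x)-z_p(y)|\le1$, and is bounded elsewhere. So $u_p$ is bounded above, and it extends across $Y$ as a psh function.

\subsubsection{Change of chart}\label{S:pot2}

Fix $x\in U(p,10)\cap U(q,10)$ with $x\notin Y$. Let $\chi$ be a cutoff that equals $1$ on $U(x,1)$ and is supported in $U(x,2)$. For $0\le t\le1$ set
\[
  f \ = \ g_p(x,\cdot)-g_q(x,\cdot)\,,\qquad
  \psi_t \ = \ g_q(x,\cdot)+t\,f\,,
\]
and
\[
  I(t) \ = \ \sum_j\int_{Y_j}\chi\,\psi_t\,(\ddc\psi_t)^{n_j}\,.
\]
The function $\psi_t$ is psh on $U(x,3)$, and is smooth away from $x$. By \eqref{E:lip} we have $|f|\le\log4$. By \eqref{E:mass}, both $|V_p(x)-I(1)|$ and $|V_q(x)-I(0)|$ are at most $c\,\nu$.

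On the support of $d\chi$ the forms $\psi_t$, $d\psi_t$ and $\ddc\psi_t$ are bounded by $c$. Differentiate $I$, and use Stokes' theorem to move $\ddc$ from $f$ to $\chi\psi_t$. The result is
\[
  \Big|\,I'(t)-\sum_j(n_j+1)\int_{Y_j}\chi\,f\,(\ddc\psi_t)^{n_j}\Big|
  \ \le \ c\,\nu\,.
\]
The measures $\chi\,(\ddc\psi_t)^{n_j}$ on $Y_j$ are positive. When $n_j\ge1$, Stokes' theorem gives
\[
  \int_{Y_j}\chi\,(\ddc\psi_t)^{n_j}
  \ = \ \int_{Y_j}\psi_t\,\ddc\chi\wedge(\ddc\psi_t)^{n_j-1}\,.
\]
So the sum of their masses, including the terms with $n_j=0$, is at most $c\,\nu$. Hence $|I'(t)|\le c\,\nu$, and $|V_p(x)-V_q(x)|\le c\,\nu$. This proves (ii) off $Y$. An inequality between psh functions that holds off $Y$ holds everywhere.

\subsubsection{The singularity along $Y$}\label{S:pot3}

Near a smooth point $y_0$ of $Y$ choose coordinates $(y,\tau)\in\bC^n\times\bC^{N-n}$ in which $Y=\{\tau=0\}$. Repeat \S\ref{S:pot2} with these coordinates in place of $z_q$, and with a fixed cutoff $\chi$ that equals $1$ near $y_0$ and has small support. The constants now depend on $y_0$. For $x=(y',\tau)$ near $y_0$ we find that $V_p(x)$ differs by a bounded amount from
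\[
  \int_{\bC^n}\chi\,\psi\,(\ddc\psi)^n\,,\qquad
  \psi(y) \ = \ \tfrac12\log\big(|y-y'|^2+|\tau|^2\big)\,.
\]
Substitute $y=y'+|\tau|\,w$. Then $\psi=\log|\tau|+\frac12\log(1+|w|^2)$, and $(\ddc\psi)^n$ becomes the Fubini--Study probability measure on $\bC^n$. For this measure $\log(1+|w|^2)$ is integrable, and the set where $\chi\ne1$ has mass $O(|\tau|^2)$. So the integral is $\log|\tau|+O(1)$. This proves (i), and completes the proof of Lemma \ref{L:pot}. \hfill\qed

\subsection{Definition of the ideal}\label{S:berg}

By Lemma \ref{L:pot}(ii), the sheaves $\cJ(Nu_p)$ agree on overlaps. They are trivial off $Y$, and so define a coherent ideal
\[
  \fa \ \subset \ \cO_X\,,\qquad \fa\big|_{U(p,10)} \ = \ \cJ(Nu_p)\,.
\]
The function $\dist(\cdot,Y)^{-2N}$ is not integrable near any smooth point of $Y$. So Lemma \ref{L:pot}(i) shows that the zero set of $\fa$ is exactly $Y$.

\begin{lemma}\label{L:berg}
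For each $p\in S$ there is a psh function $v_p$ on $U(p,1)$ so that $v_p-\log|\fa|$ is locally bounded, and $v_p\le v_q+c\,\nu$ on $U(p,1)\cap U(q,1)$.
\end{lemma}

\begin{proof}
Let $\Omega_p=\{|z_p|<4\}$, so that $U(p,2)\subset\Omega_p\subset U(p,8)$. Let $\cH_p$ be the Hilbert space of $f\in\cO(\Omega_p)$ with
\[
  \|f\|_p^2 \ = \ \int_{\Omega_p}|f|^2\,e^{-2Nu_p}\,\omega^N \ < \ \infty\,.
\]
If $\{f_i\}$ is an orthonormal basis, then
\[
  v_p \ = \ \tfrac12\log\sum_i|f_i|^2 \ = \ \sup_{\|f\|_p\le1}\log|f|
\]
is psh. By \S\ref{S:mult}\ref{i:nadel} the space $\cH_p$ generates $\fa$, so $v_p-\log|\fa|$ is locally bounded below. For the upper bound, take generators $a_1,\dots,a_l$ of $\fa$ on a small Stein open set $W\subset\Omega_p$. The map $\cO(W)^l\to\fa(W)$ is a surjection of Fr\'echet spaces, and the unit ball of $\cH_p$ is bounded in $\fa(W)$. By the open mapping theorem, on each compact subset of $W$ the elements of that ball are bounded by a fixed multiple of $|\fa|$.

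Now fix $x\in U(p,1)\cap U(q,1)$ with $x\notin Y$, and let $\|f\|_p\le1$. Let $\chi$ be a cutoff that equals $1$ on $U(x,\frac12)$ and is supported in $U(x,1)\subset\Omega_p\cap\Omega_q$. Use \S\ref{S:mult}\ref{i:horm} to solve $\overline\partial h=f\,\overline\partial\chi$ on $\Omega_q$, with the weight
\[
  \varphi \ = \ Nu_q+N\log|z_q-z_q(x)|\,.
\]
By Lemma \ref{L:pot}(ii) and \eqref{E:mass} we obtain $\int_{\Omega_q}|h|^2e^{-2\varphi}\,\omega^N\le e^{c\nu}$. The function $h$ is holomorphic near $x$, and the weight forces $h(x)=0$. So $\tilde f=\chi f-h$ lies in $\cH_q$, with $\tilde f(x)=f(x)$ and $\|\tilde f\|_q\le e^{c\nu}$. Taking the supremum over $f$ gives $v_p(x)\le v_q(x)+c\,\nu$.
\end{proof}

\subsection{Degrees on curves}\label{S:glue}

\begin{lemma}\label{L:glue}
Let $C$ be a compact Riemann surface, $\sigma:C\to X$ a holomorphic map with image in $S$, and $L$ a line bundle on $C$. Suppose that for each $p\in S$ the bundle $L$ has a metric over $\sigma^{-1}U(p,1)$ whose local weights $\phi_p$ are subharmonic and locally bounded. Suppose also that $|\phi_p-\phi_q|\le b$ on overlaps. Then
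\[
  \deg L \ \ge \ -c\,b\int_C\sigma^*\omega\,.
\]
\end{lemma}

\noindent Here the weight of a metric in a holomorphic frame $e$ is $-\log\|e\|$, and all weights are computed in the same frame.

\begin{proof}
Choose a finite set $S_0\subset S$ so that the balls $U(q,\frac18)$, $q\in S_0$, cover $S$. Define
\[
  \phi(x) \ = \ \max\big\{\,\phi_p(x)-16\,b\,|z_p(\sigma(x))|^2
  \ : \ p\in S_0\,,\ \sigma(x)\in U(p,1)\,\big\}\,.
\]
These are the weights of a bounded metric on $L$. If $\dist(\sigma(x),p)\ge\frac34$, then $|z_p|^2\ge\frac9{64}$ at $\sigma(x)$. On the other hand, $|z_q|^2\le\frac4{64}$ there for some $q\in S_0$. So the term indexed by $p$ is at most the term indexed by $q$, and may be omitted. Thus $\phi$ is locally the maximum of a fixed finite set of functions, each satisfying $\ddc\ge-c\,b\,\sigma^*\omega$. The form $\sigma^*\omega$ has local potentials, since $C$ is a curve. So $\ddc\phi\ge-c\,b\,\sigma^*\omega$, and we integrate over $C$.
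\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ideal}]
Let $a$ be a local equation of $A$ on $X'$. By Lemma \ref{L:berg}, the function $\mu^*v_p-\log|a|$ is psh off $A$ and is locally bounded. So it extends across $A$ as a locally bounded psh function $\phi_p$. The $\phi_p$ are the weights, in the frame $a$, of a metric on $\cO(-A)$ over $\mu^{-1}U(p,1)$. We have $|\phi_p-\phi_q|\le c\,\nu$ off $A$, and therefore everywhere. Pull back to the normalization of $C$ and apply Lemma \ref{L:glue}.
\end{proof}

The same argument bounds two other degrees.

\begin{corollary}\label{C:deg}
Let $\mu:X'\to X$ be a holomorphic map from a complex manifold, and let $C\subset\mu^{-1}(S)$ be an irreducible compact curve. Let $x,y\in Y$, and suppose that $\fm_x\fm_y\,\cO_{X'}=\cO(-P)$ for a divisor $P$. Then both $\mu^*K_X\cdot C$ and $P\cdot C$ are at most $c\int_C\mu^*\omega$.
\end{corollary}

\begin{proof}
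Each chart defines a flat metric on $K_X^{-1}$, and the Jacobians of the transition maps have modulus between $4^{-N}$ and $4^N$. So Lemma \ref{L:glue} gives the first bound.

On $U(p,1)$ set $v_p^x=\log|z_p-z_p(x)|$ if $\dist(p,x)<2$, and $v_p^x=0$ otherwise. By \eqref{E:lip}, each $v_p^x$ differs by at most $c$ from $\log\min\{1,\dist(\cdot,x)\}$. Now repeat the proof of Theorem \ref{T:ideal} with $v_p^x+v_p^y$ in place of $v_p$.
\end{proof}

\section{Extension of sections}\label{S:ext}

This section contains the proof of Theorem \ref{T:crit}. The extension theorem is stated in \S\ref{S:ext1} and proved in \S\ref{S:ext2}. It is combined with Theorem \ref{T:ideal} in \S\ref{S:ext3}.

\subsection{The extension theorem}\label{S:ext1}

Let $Y\subset X$ be a compact analytic subset that is projective, with $\dim Y<N$. Let $\fa$ be a coherent ideal with zero set $Y$, and let $\fb$ be a coherent ideal whose zero set lies in $Y$. After shrinking $X$ around $Y$, there is a finite composition $\mu:X'\to X$ of blow-ups, with smooth centers over $Y$, so that
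\[
  \fa\,\cO_{X'} \ = \ \cO(-A)\,,\qquad \fb\,\cO_{X'} \ = \ \cO(-P)\,,
\]
and $\mu^{-1}(Y)=\bigcup E_i$ is a simple normal crossing divisor \cite{Wlo}. Let $R=K_{X'}-\mu^*K_X$ be the Jacobian divisor. By the change of variables formula,
\begin{equation}\label{E:J}
  \cJ(\fb^s\fa^t) \ = \ \mu_*\cO(R-sP-tA)
\end{equation}
for integers $s,t\ge0$. We write line bundles additively when convenient.

\begin{theorem}\label{T:ext}
Let $M$ be a line bundle on $X$, and let $s,T\ge0$ be integers. Suppose that there is an ample $\bQ$--line bundle $H$ on $Y$ so that
\begin{equation}\label{E:nef}
  \mu^*(M-K_X-H)-sP-tA
\end{equation}
is nef on every $E_i$, for all $0\le t\le T$. Then
\[
  H^q\big(X\,,\,M\otimes\cJ(\fb^s)/\cJ(\fb^s\fa^T)\big) \ = \ 0
  \qquad\text{for all } q>0\,.
\]
In particular, every section of $M$ on the subspace defined by $\cJ(\fb^s)$ extends to the subspace defined by $\cJ(\fb^s\fa^T)$.
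\end{theorem}

\subsection{Proof of Theorem \ref{T:ext}}\label{S:ext2}

\subsubsection{Separating the jumping numbers}

Write $A=\sum a_iE_i$. Every $a_i$ is positive. Since $\mu$ is a composition of blow-ups, the negative of some effective divisor supported on $\bigcup E_i$ is $\mu$--ample. Taking a small multiple, we obtain a $\bQ$--divisor $F=\sum f_iE_i$ so that
\begin{equation}\label{E:F}
  \mu^*H-F \quad\text{is ample on every } E_i\,.
\end{equation}
In particular, the $E_i$ are projective. Ampleness is an open condition. So we may assume that $0<f_i<1$ for all $i$, and that $a_jf_i-a_if_j\notin\bZ$ for $i\ne j$. By \eqref{E:F}, the divisor $-F$ is ample on every fibre of $\mu$, and so is $\mu$--ample.

For rational $0\le t\le T$ set
\[
  \Delta_t \ = \ F+sP+tA\,,\qquad
  \cJ_t \ = \ \mu_*\cO(R-\lfloor\Delta_t\rfloor)\,.
\]
By \eqref{E:J}, we have $\cJ_0=\cJ(\fb^s)$ and $\cJ_T=\cJ(\fb^s\fa^T)$. The divisor $\lfloor\Delta_t\rfloor$ jumps at finitely many rational values of $t$. By the choice of the $f_i$, exactly one coefficient jumps at each of them. It suffices to show that $M\otimes\cJ_{t'}/\cJ_t$ has no higher cohomology when $t$ is such a value and $t'$ is slightly smaller.

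\subsubsection{Reduction to one divisor}

Let $E$ be the component that jumps at $t$. Then $\lfloor\Delta_t\rfloor=\lfloor\Delta_{t'}\rfloor+E$, and we have an exact sequence
\[
  0 \ \to \ \cO(R-\lfloor\Delta_t\rfloor) \ \to \
  \cO(R-\lfloor\Delta_{t'}\rfloor) \ \to \ \cG \ \to \ 0\,,
\]
with $\cG=\cO_E(R+E-\lfloor\Delta_t\rfloor)$. The bundles $\cO(-A)$ and $\cO(-P)$ are generated by sections locally over $X$. So $-\Delta_t$ and $-\Delta_{t'}$ are $\mu$--ample. By \S\ref{S:mult}\ref{i:local}, the first two sheaves in the sequence have no higher direct images. Therefore $\cG$ has none, and $\mu_*\cG=\cJ_{t'}/\cJ_t$. This gives
\begin{equation}\label{E:leray}
  H^q(X\,,\,M\otimes\cJ_{t'}/\cJ_t) \ = \ H^q(E\,,\,\mu^*M\otimes\cG)\,.
\end{equation}

\subsubsection{Vanishing on the divisor}

The fractional part $\{\Delta_t\}$ does not contain $E$. So it restricts to a divisor on $E$ with simple normal crossing support and coefficients in $[0,1)$. By adjunction,
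\[
  \mu^*M\otimes\cG \ \equiv \ K_E\,+\,\{\Delta_t\}\big|_E
  \,+\,\big(\mu^*(M-K_X)-\Delta_t\big)\big|_E\,.
\]
The last term is the sum of the nef class \eqref{E:nef} and the ample class \eqref{E:F}. So \eqref{E:leray} vanishes for $q>0$, by \S\ref{S:mult}\ref{i:kv}. \hfill\qed

\subsection{Completing the proof of Theorem \ref{T:crit}}\label{S:ext3}

We may assume that $\dim Y<N$. Otherwise replace $X$ by $X\times\bC$, with the product metric. This preserves the density and the existence of standard charts, and the old $Y^{(k)}$ is a closed subspace of the new one.

Take $S=Y$, and let $\fa$ be the ideal of Theorem \ref{T:ideal}. Fix points $x,y\in Y$, possibly equal. Set
\[
  \fb \ = \ \fm_x\fm_y\,,\qquad s \ = \ N+2\,,\qquad T \ = \ N+k+1\,.
\]
A projective embedding of $Y$ extends locally to a holomorphic map on $X$. So its Fubini--Study form is bounded by a multiple of $\omega$ along all curves in $Y$. Hence there is an ample $\bQ$--line bundle $H$ on $Y$ with $H\cdot C\le\int_C\omega$ for every curve $C\subset Y$.

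Choose $\mu$ as in \S\ref{S:ext1}, over a neighborhood of $Y$ on which $M$ is defined. Let $C\subset\mu^{-1}(Y)$ be an irreducible curve. By \eqref{E:crit}, Theorem \ref{T:ideal} and Corollary \ref{C:deg}, the degree of \eqref{E:nef} on $C$ is at least
\[
  \big(\,c_N\,k\,\nu-c-1-(N+2)\,c-(N+k+1)\,c\,\nu\,\big)\int_C\mu^*\omega\,.
\]
Since $k\ge1$ and $\nu\ge1/c$, this is nonnegative once $c_N$ is large enough in terms of $N$. So Theorem \ref{T:ext} applies.

Set $\cJ=\cJ(\fb^s\fa^T)$. By \S\ref{S:mult}\ref{i:skoda},
\[
  \cJ(\fb^s) \ \subset \ \fb
  \qquad\text{and}\qquad
  \cJ \ \subset \ \cJ(\fa^T) \ \subset \ \fa^k \ \subset \ \cI_Y^k\,.
\]
The sheaf $\cO/\cJ(\fb^s)$ is supported at $x$ and $y$. So every section of $M\otimes\cO/(\fb+\cI_Y^k)$ lifts to $M\otimes\cO/\cJ(\fb^s)$. By Theorem \ref{T:ext} it lifts further to $M\otimes\cO/\cJ$, and the lift restricts to $Y^{(k)}$. Thus
\[
  H^0(Y^{(k)},M) \ \to \ H^0\big(M\otimes\cO/(\fm_x\fm_y+\cI_Y^k)\big)
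\]
is onto for all $x$ and $y$. That is, the sections of $M$ separate points and Zariski tangent vectors of $Y^{(k)}$, and $M$ is very ample there.

Theorem \ref{T:ext} also shows that $M\otimes\cO/\cJ$ has no higher cohomology. The kernel of $\cO/\cJ\to\cO/\cI_Y^k$ is coherent and supported on $Y$, so it has no cohomology in degree $n+1$ after twisting by $M$. Hence $H^n(Y^{(k)},M)=0$ when $n\ge1$. \hfill\qed

\section{Period images}\label{S:period}

\subsection{Proof of Theorem \ref{T:main}}\label{S:prfmain}

Choose holomorphic coordinates at one point of $D$ whose differential there is an isometry. Dilating them, and translating by $G$, we find a number $a>400$ so that $(D,\lambda^2\omega)$ has a standard chart at every point whenever $\lambda\ge a$. The number $a$ depends only on $D$.

Set $\lambda=a/\rho$. The domain of the chart at $p$ lies within $\omega$--distance $200/\lambda<\rho/2$ of $p$. If $p$ lies over $Y$, this domain is therefore disjoint from its nontrivial $\Gamma$--translates. So $(\GsD,\lambda^2\omega)$ has a standard chart at every point of $Y$. By Lemma \ref{L:proj}, the set $Y$ is projective, and in the rescaled metric
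\begin{equation}\label{E:scale}
  \nu(Y) \ \le \ \lambda^{2n}\deg Y
  \qquad\text{and}\qquad
  \int_C\lambda^2\omega \ = \ \lambda^2\,\Lambda\cdot C
\end{equation}
for every compact horizontal curve $C$. So $M=\Lambda^m$ satisfies \eqref{E:crit} as soon as $m\ge c_N\,k\,\lambda^{2n+2}\deg Y$. We may take $c_D=c_N\,a^{2N+2}$.

The preimage of $Y$ in a finite cover $\Gamma'\bs D$ is compact and horizontal. The standard charts lift, and the density is unchanged. So the same $m$ works. \hfill\qed

\subsection{Monodromy without unipotent elements}

In this subsection $D$ is the full period domain. As a homogeneous hermitian manifold it is determined by the Hodge numbers.

\begin{lemma}\label{L:kron}
There is $0<\rho_D\le1$ with the following property. If $\gamma\in G$ has integral characteristic polynomial and moves some point of $D$ a distance less than $\rho_D$, then $\gamma$ is quasi-unipotent.
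\end{lemma}

\begin{proof}
Suppose not, and take counterexamples $\gamma_i$ whose displacements tend to zero. After conjugating, we may assume that $\dist(o,\gamma_i\,o)\to0$ for a fixed $o\in D$. The stabilizer of $o$ is compact, and a subsequence converges to an element of it. The characteristic polynomials are integral, so they are eventually equal to that of the limit. Their roots then have modulus one. By Kronecker's theorem they are roots of unity, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:aniso}]
First suppose that $\Gamma$ is torsion-free. Then $1$ is its only quasi-unipotent element. Let $\overline B$ be a smooth projective completion with normal crossing boundary. The local monodromies are quasi-unipotent \cite[Lemma 4.5]{Sch}, and therefore trivial. So $\Phi$ extends to $\overline B$ \cite[Theorem 9.5]{Gr3}, and $\wp=\Phi(\overline B)$ is a compact horizontal analytic subset. By Lemma \ref{L:kron} we may apply Theorem \ref{T:main} with $\rho=\rho_D$.

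In general, let $\Gamma'\subset\Gamma$ be the kernel of reduction modulo $3$. It is torsion-free, and the order $e$ of $\Sigma=\Gamma/\Gamma'$ is bounded in terms of the rank. The corresponding finite \'etale cover of $B$ has a compact period image $\wp'\subset\Gamma'\bs D$. We have $\wp=\wp'/\Sigma$ and $1\le\deg\wp'\le e\,\deg\wp$. By the first case, $\Lambda^{m'}$ is very ample on $\wp'$ for some $m'\le c\,\deg\wp$. By Lemma \ref{L:quot}, the invariant sections of weight $m=e^2m'$ embed $\wp$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:bounds}]
Fix $m\le c\,d$ so that $\Lambda^m$ satisfies \eqref{E:crit} on $\wp$, with $k=1$.

(i) The embedding by $\Lambda^m$ has degree $m^nd$. The Zariski tangent spaces of $\wp$ have dimension at most $N$. So the secant lines and embedded tangent spaces sweep out a set of dimension at most $2N+1$, and a general projection embeds $\wp$ in $\bP^{2N+1}$ with the same degree. Subvarieties of bounded degree in a fixed projective space form finitely many families. Each is cut out, as a set, by equations of degree at most its own. So the bound on Betti numbers follows from \cite{Mil}.

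(ii) By Theorem \ref{T:crit} we have $H^1(\wp,\Lambda^m)=0$. Riemann--Roch gives $md+1-p_a(\wp)=h^0(\wp,\Lambda^m)\ge1$. So $p_a(\wp)\le md$.

(iii) We may assume that $n<N$, since otherwise $\wp$ is a connected component of $\GsD$. By Lemma \ref{L:kron}, the rescaled metric of \S\ref{S:prfmain} has standard charts at all points of $\GsD$. Apply Theorem \ref{T:ideal} with $Y=\wp$ and $S=\wp\cup C$, and with $X'$ the normalization of $C$. The divisor $A$ is effective, and its support is the preimage of $C\cap\wp$. By \eqref{E:scale} its degree is at most $c\,d\,\deg C$.
\end{proof}

\section{Hermitian symmetric factors}\label{S:herm}

Theorem \ref{T:crit} also applies at infinity when the ambient space has a suitable partial completion. Let $X_1=\Gamma_1\bs D_1$, where $D_1$ is a hermitian Mumford--Tate domain on which every tangent direction is horizontal, and $\Gamma_1$ is neat and arithmetic. Let $D_2$ be any period domain. Write $\Lambda=\Lambda_1+\Lambda_2$ for the Griffiths bundle of the product. The bundle $\Lambda_1$ extends to an ample $\bQ$--line bundle on a projective completion of $X_1$ \cite{BB,BFMT}. We compute degrees with this extension.

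\begin{theorem}\label{T:herm}
Let $\Phi:B\to X_1\times(\Gamma_2\bs D_2)$ be a period map. Assume that $\Gamma_2$ preserves a lattice and contains no quasi-unipotent element other than $1$. Then sections of $\Lambda^m$ embed $\wp$ as a locally closed subvariety of projective space, for some $m\le c\,\deg\wp$. The constant $c$ depends only on $X_1$ and $D_2$.
\end{theorem}

\begin{proof}
Resolve the completion of $X_1$ by blow-ups in the boundary. We obtain a smooth projective $\overline X_1$, an integer $a\ge1$ and an effective boundary divisor $E$ so that $a\Lambda_1-E$ is an ample line bundle. Set
\[
  X \ = \ \overline X_1\times(\Gamma_2\bs D_2)\,,\qquad L \ = \ a\Lambda-E\,.
\]
Let $\omega$ be the sum of a K\"ahler form in $c_1(a\Lambda_1-E)$ and $a$ times the invariant form on $D_2$. By Lemma \ref{L:kron}, there is $\lambda$, depending only on $X_1$ and $D_2$, so that $(X,\lambda^2\omega)$ has standard charts at all points.

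The first component of $\Phi$ is algebraic \cite{Bor}. The second extends to every normal crossing completion of $B$, as in the proof of Theorem \ref{T:aniso}. So $\Phi$ extends to a holomorphic map $\overline B\to X$ for a suitable $\overline B$. Its image $Y$ is the closure of $\wp$. Apply Lemma \ref{L:proj}, with $T'$ the sum of $T\overline X_1$ and the horizontal subbundle of the second factor. As in \S\ref{S:prfmain}, Theorem \ref{T:crit} then shows that $L^j$ is very ample on $Y$ when $j\ge c_N\,\lambda^{2n+2}\,L^n\cdot Y$, where $n=\dim Y$.

Both $L$ and $\Lambda$ are nef on $Y$, and $Y\not\subset E$. Therefore
\[
  (a\Lambda)^n\cdot Y-L^n\cdot Y \ = \
  \sum_{i=0}^{n-1}E\cdot(a\Lambda)^i\cdot L^{n-1-i}\cdot Y \ \ge \ 0\,.
\]
So $1\le L^n\cdot Y\le a^n\deg\wp$. Since $L^j$ restricts to $\Lambda^{aj}$ on $\wp$, the theorem follows.
\end{proof}

\appendix

\section{Sharpness of the numerical criterion}\label{S:eg}

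Let $C$ be a compact Shimura curve of genus $g\ge2$, and let $X=C\times C$. Let $K_1$ and $K_2$ be the two pullbacks of $K_C$. Take $\omega$ to be a fixed large multiple of the product Poincar\'e metric, so that standard charts exist everywhere. For $j\ge3$ choose a smooth connected curve $Y\in|j(K_1+K_2)|$. Its area is proportional to $j$, and so $\nu(Y)$ lies between two fixed positive multiples of $j$.

For $k\ge1$ set $M=(jk-1)K_1$. Since $K_1\cdot Y$ is a fixed multiple of $\int_Y\omega$, there is $\varepsilon>0$, independent of $j$ and $k$, so that
\[
  M\cdot Y \ \ge \ \varepsilon\,k\,\nu(Y)\int_Y\omega\,.
\]
The K\"unneth formula gives $H^1(X,M-kY)=H^1(X,-K_1-jkK_2)=0$. So every section of $M$ on $Y^{(k)}$ extends to $X$, and is pulled back from the first factor. The first projection $Y\to C$ has degree $j(2g-2)>1$. Hence $M$ is not very ample on $Y^{(k)}$, and the factor $k\,\nu(Y)$ in \eqref{E:crit} cannot be replaced by one of smaller order.

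\section{Finite quotient lemma}

The following standard fact was used in the proof of Theorem \ref{T:aniso}.

\begin{lemma}\label{L:quot}
Let a group $\Sigma$ of order $e$ act on a projective variety $Y$ and on a very ample line bundle $L$. Then the invariant sections of $L^{e^2}$ embed $Y/\Sigma$.
\end{lemma}

\begin{proof}
For $s\in H^0(Y,L)$ set $\mathrm{Nm}(s)=\prod_{\sigma\in\Sigma}\sigma s$. The invariant affine open sets $\{\mathrm{Nm}(s)\ne0\}$ cover $Y$. The coordinate ring of such a set is generated by the ratios $w/\sigma s$, with $w\in H^0(Y,L)$ and $\sigma\in\Sigma$. These ratios span a $\Sigma$--stable vector space. By Noether's bound, the ring of invariants is generated by invariant polynomials of degree at most $e$ in them. Each such polynomial is the quotient of an invariant section of $L^{e^2}$ by $\mathrm{Nm}(s)^e$.
\end{proof}

\end{document}
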